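# Beyond the energy threshold: global regularity for hyperdissipative Navier–Stokes and rigidity of self-similar Euler collapse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Navier–Stokes equations on $\mathbb R^d$, $d\ge3$, with dissipation symbol $|\xi|^{(d+2)/2}/g(|\xi|)$. Tao conjectured, and Barbato, Morandin and Romito proved, global regularity when $\int^\infty \frac{ds}{s\,g(s)}=\infty$. This condition is optimal for general energy-conserving nonlinearities with the same scaling. We show that it is not optimal for the true nonlinearity. For nondecreasing, slowly varying $g$, every smooth solution is global as soon as $\int^\infty \frac{\log(2+g(s))}{s\,g(s)}\,ds=\infty$. We also prove that the three-dimensional Euler equations have no nonconstant, sublinear, $C^1$ self-similar profile with similarity exponent $0<\gamma<1/2$. No symmetry or outgoing condition is assumed. Both proofs combine vorticity transport with incompressibility.

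## 1. Introduction

In three dimensions, a unit of energy concentrated at frequency $\lambda$ can produce strain of size $\lambda^{5/2}$. This exponent limits what energy estimates can prove, and it appears twice in the work of Cheskidov and Shvydkoy [CS]. It is the order of dissipation at which they obtain global regularity, up to a logarithm. It is also the exponent in their regularity criterion $\Lambda\in L^{5/2}_t$ for the dissipation wavenumber, where the scale-invariant exponent would be $2$. We prove one theorem related to each of these limits.

### 1.1. Global regularity

Let $d\ge3$ and $\beta=(d+2)/2$. Consider on $\mathbb R^d$ the system

$$\partial_tu+u\cdot\nabla u+\nabla p+Lu=0,\qquad \operatorname{div}u=0,\qquad \widehat{Lu}=m\,\hat u, \tag{1}$$

with $m(\xi)=|\xi|^\beta/g(|\xi|)$ and $g$ nondecreasing. Global regularity for all smooth data is known in the following cases.

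- Lions [L] treated constant $g$.
- Tao [T1] treated $\int_1^\infty \frac{ds}{s g(s)^2}=\infty$. Cheskidov and Shvydkoy [CS] gave a short proof for $g\sim\log^{1/2}$.
- Barbato, Morandin and Romito [BMR] proved Tao's conjecture that it suffices to have

$$\int_1^\infty\frac{ds}{s\,g(s)}=\infty. \tag{2}$$

Condition (2) is the threshold for arguments based on the energy budget. A cascade that spends one turnover time in each dyadic shell loses a fraction of about $1/g(2^n)$ of its energy in shell $n$. If (2) fails, these losses are summable. Tao [T2, Remark 5.2] describes a dyadic model, with the same scaling and energy identity, that blows up in this way. For this reason (2) is called optimal in [BMR].

Colombo and Haffter [CH] go below the Lions exponent, but by an amount that depends on the data. For ordinary viscosity, blowup with smooth forcing has recently been established [O, LR], and unforced blowup has been announced by Alpöge and Buckmaster (see [LR, §1.3]). It remains to determine how much dissipation prevents blowup. Our main result shows that (2) is not the answer.

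Write $H^\infty=\bigcap_kH^k(\mathbb R^d)$.

**Theorem 1.** *Let $g:[0,\infty)\to(0,\infty)$ be nondecreasing, with $g(2s)/g(s)\to1$ as $s\to\infty$. Suppose that*

$$\int_1^\infty\frac{\log(2+g(s))}{s\,g(s)}\,ds=\infty. \tag{3}$$

*Then for every divergence-free $u_0\in H^\infty$, system (1) with $m(\xi)=|\xi|^\beta/g(|\xi|)$ has a unique global solution $u\in C([0,\infty);H^\infty)$ with $u(0)=u_0$.*

For example, if $g(s)=\log s\,(\log\log s)^a$ for large $s$, then (2) requires $a\le1$, while (3) allows $a\le2$. The gain is small on the scale of powers, but it enters the range in which the model equations blow up. To my knowledge, this is the first theorem in that range that holds for all data.

### 1.2. Self-similar collapse

A self-similar Euler solution $u=(T-t)^{\gamma-1}U\big(x/(T-t)^\gamma\big)$ has a profile satisfying

$$(1-\gamma)U+(\gamma y+U)\cdot\nabla U+\nabla P=0,\qquad\operatorname{div}U=0\quad\text{in }\mathbb R^3. \tag{4}$$

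Its characteristic wavenumber $(T-t)^{-\gamma}$ lies in $L^2_t\setminus L^{5/2}_t$ exactly when $2/5\le\gamma<1/2$. In this window the collapse is compatible with finite energy, and ordinary viscosity is a vanishing perturbation. Such profiles have therefore been sought as a route from Euler singularities to Navier–Stokes singularities.

Chae [C] and Chae and Shvydkoy [ChS] excluded profiles under various decay and integrability conditions. Chae and Wolf [CW] excluded finite-energy Lipschitz profiles with $\gamma=2/5$. Constantin, Ignatova and Vicol [CIV1, CIV2] proved $\gamma\ge1/2$ for profiles that are axisymmetric or satisfy a local outgoing condition. We remove these structural assumptions.

**Theorem 2.** *Let $0<\gamma<1/2$, and let $U,P\in C^1(\mathbb R^3)$ solve (4), with $|U(y)|=o(|y|)$ as $|y|\to\infty$. Then $U$ is constant.*

### 1.3. Method and scope

The idea behind Theorem 1 is as follows. Suppose that, at Reynolds number $R$, almost all the available energy has crossed a wide band of frequencies, and look backward in time. As the energy returns to larger scales, the vorticity must occupy larger volumes. Since the flow preserves volume, this vorticity must be carried by fluid that ends up with vorticity of size $R^{-c}$. Vorticity changes at most exponentially. Each scale therefore takes about $\log R$ turnover times, and dissipates $\log R$ times more than the energy budget requires. Proposition 4 makes this precise.

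A qualitative obstruction to complete energy concentration, under a Type I hypothesis, appears in [CW]. Our logarithmic functional is in the spirit of Crippa and De Lellis [CD], and the commutator estimate follows Constantin, E and Titi [CET]. Recursions for energy tails are used in [BMR]. Theorem 2 uses the self-similar Bernoulli, Kelvin and Cauchy identities (see [CIV1]) and a convergence argument of the type found in Hale and Raugel [HR].

We do not obtain global regularity for any fixed power below the Lions exponent, nor the criterion $\Lambda\in L^2_t$. Theorem 2 does not cover discretely self-similar solutions.

## 2. The energy flux

Write $\|\cdot\|$ for the $L^2$ norm, and normalize the Fourier transform to be unitary. Let $u_{>\lambda}$ and $u_{\le\lambda}$ be the sharp Fourier projections onto $|\xi|>\lambda$ and $|\xi|\le\lambda$. Constants implicit in $\lesssim$ depend only on $d$.

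In Sections 2 and 3, $m$ is any nonnegative radial symbol of polynomial growth. A *solution* is a solution of (1) that is $C^1$ in time with values in $H^\infty$.

**Lemma 3.** *Suppose that at some time a solution satisfies $\|u_{>\mu}\|\le(\lambda/\mu)^{1/2}$ for all $0<\mu\le\lambda$. Then at that time*

$$\|\nabla u_{\le\lambda}\|\lesssim\lambda,\qquad \Big|\frac d{dt}\|u_{>\lambda}\|^2+2\|L^{1/2}u_{>\lambda}\|^2\Big|\lesssim\lambda^\beta .$$

*Proof.* Put $l=u_{\le\lambda}$ and $h=u_{>\lambda}$, so that $\|h\|\le1$. The part of $u$ with $2^{-j-1}\lambda<|\xi|\le2^{-j}\lambda$ has norm at most $2^{(j+1)/2}$. Summing Bernstein's inequalities over $j\ge0$ gives

$$\|\nabla l\|\lesssim\lambda,\qquad \|l\|_\infty\lesssim\lambda^{d/2},\qquad\|\nabla l\|_\infty\lesssim\lambda^\beta.$$

Test (1) with $h$. The nonlinear term is $\langle u\cdot\nabla l,h\rangle$. Its absolute value is at most $\|\nabla l\|_\infty\|h\|^2+\|l\|_\infty\|\nabla l\|\|h\|\lesssim\lambda^\beta$. ∎

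## 3. Efficient cascades are slow

For $R>1$ define

$$A(t)^2=\int_{1<|\xi|\le R}|\xi|^\beta|\hat u(\xi,t)|^2\,d\xi+\int_{|\xi|>R}|\xi|^{9/4}|\hat u(\xi,t)|^2\,d\xi .$$

The next proposition requires no lower bound on $m$, so it also applies to the Euler equations. A cascade spending one turnover time in each shell would have $\int A^2\,dt\approx\log R$.

**Proposition 4.** *There are $c_*\in(0,1]$ and $R_*$, depending only on $d$, with the following property. Let $R\ge R_*$, and let $u$ be a solution on $[-1,0]$ with $0\le m(\xi)\le R^{-1}(1+|\xi|)^\beta$. Assume that*

1. *$\|u_{>\mu}(t)\|\le(R\mu)^{-1/2}$ for $0<\mu\le1/R$ and $t\in[-1,0]$;*
2. *$\|u_{>R}(0)\|^2\ge1-R^{-1/2}$.*

*Then*

$$\int_{-1}^0A(t)^2\,dt\ge c_*(\log R)^2.$$

*Proof.* Set

$$\ell=\log R,\qquad K=R^{1/(4d)},\qquad\theta=K^{-1/32},$$

so that $\log(1/\theta)=\ell/(128d)$. Throughout, $R$ is large. We may assume that

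$$\int_{-1}^0A^2\,dt\le\ell^2, \tag{5}$$

since otherwise there is nothing to prove.

**Step 1. Preliminary bounds.** Hypothesis 1 gives $\|u_{>1/R}\|\le1$, and it allows us to apply Lemma 3 with $\lambda=1/R$ and with $\lambda=1$. Together with the definition of $A$, this yields

$$\|\nabla u_{\le1/R}\|\lesssim R^{-1},\quad \|\nabla u_{\le1}\|\lesssim1,\quad\|\nabla u\|\lesssim1+A,\quad\|u_{>K/4}\|\lesssim K^{-9/8}A. \tag{6}$$

Lemma 3 also gives $\frac d{dt}\|u_{>1}\|^2\le C$. By hypothesis 2, there is $s_0\in(0,1]$, depending only on $d$, such that

$$\|u_{>1}(-s)\|\ge\tfrac12\qquad(0\le s\le s_0). \tag{7}$$

Fix a smooth radial function $\chi$ with $0\le\chi\le1$, equal to $1$ for $|\xi|\le1/2$ and to $0$ for $|\xi|\ge1$. Let $S$ be the multiplier with symbol $\chi(\xi/K)$. Put

$$v=Su,\qquad w_{ij}=\partial_iv_j-\partial_jv_i,\qquad W(t)=\|\nabla v(t)\|.$$

Hölder's inequality and $\|u_{>1}\|\le1$ give $\int_{1<|\xi|\le R}|\xi|^2|\hat u|^2\le A^{4/\beta}$. Hence

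$$W\lesssim K,\qquad W\lesssim1+A,\qquad W^\beta\lesssim1+A^2. \tag{8}$$

At time $0$, the part of $u$ with $1/R<|\xi|\le R$ has norm at most $R^{-1/4}$. Using this and the upper bound on $m$, we obtain

$$\|w(0)\|\lesssim R^{-1}+KR^{-1/4}\lesssim K^{-1},\qquad\|Lw(t)\|\lesssim R^{-1}K^{\beta+1}\le K^{-1}. \tag{9}$$

**Step 2. The filtered vorticity equation.** Let $B(a,b)=S(a\otimes b)-Sa\otimes Sb$. Then

$$\partial_tv+v\cdot\nabla v+\nabla Sp+Lv=-\operatorname{div}B(u,u).$$

Taking the antisymmetric gradient gives

$$(\partial_t+v\cdot\nabla)w_{ij}=-(\partial_iv_k)w_{kj}-(\partial_jv_k)w_{ik}-Lw_{ij}+F_{ij}, \tag{10}$$

where $F$ is a linear combination of second derivatives of $B(u,u)$.

The convolution kernel $\eta_K$ of $S$ has integral one. Therefore

$$B(a,b)(x)=\frac12\iint\eta_K(y)\eta_K(z)\,[a(x-y)-a(x-z)]\otimes[b(x-y)-b(x-z)]\,dy\,dz.$$

It follows that $\|B(a,b)\|_{L^1}\lesssim K^{-1}\|\nabla a\|\|b\|$. The same bound holds with $a$ and $b$ exchanged on the right.

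Take $a=u_{\le K/4}$ and $b=u_{>K/4}$. Then $B(a,a)=0$, so $B(u,u)=B(a,b)+B(b,u)$. Also, $B(u,u)$ has Fourier support in $|\xi|\le2K$. Bernstein's inequality in $L^1$ and (6) give

$$\|F\|_{L^1}\lesssim K\|\nabla u\|\,\|u_{>K/4}\|\lesssim K^{-1/8}(1+A)A.$$

By (5),

$$\int_{-1}^0\|F\|_{L^1}\,dt\lesssim\theta^4\ell^2\lesssim\theta^3. \tag{11}$$

**Step 3. A logarithmic estimate.** Let $\phi=\log(1+|w|/\theta)$. The function $z\mapsto\frac12\log^2(1+|z|/\theta)$ is $C^1$. Its gradient at $z=w$ has length

$$\frac{\phi}{\theta+|w|}\le\frac{\min(\phi,1)}\theta.$$

Multiply (10) by this gradient and integrate. The transport term vanishes because $\operatorname{div}v=0$, and we obtain

$$\Big|\frac d{dt}\|\phi\|^2\Big|\lesssim\|\phi\|\big(W+\theta^{-1}\|Lw\|\big)+\theta^{-1}\|F\|_{L^1}.$$

Thus $\Phi=(\theta^2+\|\phi\|^2)^{1/2}$ satisfies

$$|\Phi'|\lesssim W+\theta^{-1}\|Lw\|+\theta^{-2}\|F\|_{L^1},\qquad\Phi(0)\le\theta+\theta^{-1}\|w(0)\|.$$

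Integrating backward from time $0$, and using (9) and (11), gives

$$\|\phi(-s)\|\lesssim y(s):=\theta+\int_{-s}^0W(t)\,dt\qquad(0\le s\le1). \tag{12}$$

By (5) and (8), $y(s)\lesssim\ell$.

**Step 4. Significant vorticity occupies little volume.** Fix a time $-s$ with $0\le s\le s_0$, and let $E=\{|w|>\theta^{1/2}\}$. On $E$ we have $\phi\ge\frac12\log(1/\theta)\gtrsim\ell$. Off $E$, concavity of the logarithm gives $|w|\le\theta^{1/2}\phi$. By (12),

$$|E|\lesssim(y/\ell)^2,\qquad\|w1_{E^c}\|\lesssim\theta^{1/2}\ell.$$

Since $\Delta v_j=\partial_iw_{ij}$, we have $|\hat v|\lesssim|\xi|^{-1}|\hat w|$. The embedding $L^{2d/(d+2)}\subset\dot H^{-1}$ and Hölder's inequality now give

$$\|v_{>1}\|\lesssim\|w1_E\|_{L^{2d/(d+2)}}+\|w1_{E^c}\|\lesssim|E|^{1/d}W+\theta^{1/2}\ell.$$

Moreover, $\|u-v\|\lesssim K^{-9/8}A$ by (6). Combine these bounds with (7). The term $\theta^{1/2}\ell$ tends to zero as $R\to\infty$ and can be absorbed. Since $y'(s)=W(-s)$, we find

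$$1\lesssim\Big(\frac{y(s)}\ell\Big)^{2/d}y'(s)+K^{-9/8}A(-s)\qquad(0\le s\le s_0). \tag{13}$$

**Step 5. Integration.** By (13) and (5),

$$s\lesssim\ell^{-2/d}y(s)^{1+2/d}+K^{-9/8}\ell.$$

The last term equals $\theta^{36}\ell$, so it can be absorbed when $s\ge\theta$. Hence $y(s)\gtrsim\ell^{1/\beta}s^{1-1/\beta}$ on $[\theta,s_0]$. On this interval $\ell^{1/\beta}s^{1-1/\beta}\ge\ell^{1/\beta}\theta$, so the term $\theta$ in the definition of $y$ can also be absorbed. We conclude that

$$\frac1s\int_{-s}^0W\,dt\gtrsim\Big(\frac\ell s\Big)^{1/\beta}\qquad(\theta\le s\le s_0).$$

Finally, (8) and Hardy's inequality in $L^\beta$ give

$$1+\int_{-1}^0A^2\,dt\gtrsim\int_{-s_0}^0W^\beta\,dt\gtrsim\int_\theta^{s_0}\Big(\frac1s\int_{-s}^0W\,dt\Big)^\beta ds\gtrsim\ell\log\frac{s_0}\theta\gtrsim\ell^2 .$$

This proves the proposition for large $R$. ∎

## 4. Proof of Theorem 1

Since $m\ge0$, the standard energy method gives a unique maximal solution on an interval $[0,T)$. If $T<\infty$, then $\|u(t)\|_{H^k}$ is unbounded for every integer $k>\beta$. We may assume $u_0\ne0$.

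### 4.1. A Reynolds number at each frequency

By the assumptions on $g$, we have $g(\rho s)/g(s)\to1$ as $s\to\infty$ for each fixed $\rho\ge1$. Also, for each $\varepsilon\in(0,1]$ there is $s_\varepsilon$ such that

$$g(\rho s)\le2\rho^\varepsilon g(s)\qquad(\rho\ge1,\ s\ge s_\varepsilon). \tag{14}$$

Since $g(0)>0$, there is then a constant $C_g\ge2$ with

$$g(\rho s)\le C_g\,\rho^{1/4}g(s)\qquad(\rho\ge1,\ s>0). \tag{15}$$

Define the tail, its envelope, and the Reynolds number by

$$e(\lambda)=\sup_{0\le t<T}\|u_{>\lambda}(t)\|,\qquad X(\lambda)=\sup_{0<\mu\le\lambda}\Big(\frac\mu\lambda\Big)^{1/2}e(\mu),\qquad\mathcal R(\lambda)=X(\lambda)g(\lambda).$$

Then $e\le X$ and $0<X\le\|u_0\|$. The function $e$ is nonincreasing, so splitting the supremum at $\lambda$ gives $X(\rho\lambda)\le\max\{\rho^{-1/2}X(\lambda),e(\lambda)\}$ for $\rho\ge1$. In particular, $X$ is nonincreasing and

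$$X(4\lambda)\le\max\{\tfrac12X(\lambda),\,e(\lambda)\}. \tag{16}$$

For $\lambda\ge1$ we have $X(\lambda)\ge\lambda^{-1/2}X(1)$. Since $u_0\in H^\infty$, it follows that

$$\|(u_0)_{>\lambda}\|\le\tfrac14X(\lambda)\qquad\text{for all large }\lambda. \tag{17}$$

Given $\lambda$ and $N>0$, write $X=X(\lambda)$ and rescale by

$$\tilde u(x,t)=X^{-1}N^{-d/2}\,u\Big(\frac xN,\frac t{XN^\beta}\Big).$$

Then $\tilde u$ solves (1) with symbol $\tilde m$, where

$$\tilde m(\xi)=\frac{|\xi|^\beta}{Xg(N|\xi|)},\qquad\sup_t\|\tilde u_{>\mu}(t)\|=\frac{e(N\mu)}X. \tag{18}$$

### 4.2. Two estimates for the loss of energy

**Lemma 5.** *There is $R_1=R_1(d,g)$ such that, for all large $\lambda$ with $R:=\mathcal R(\lambda)\ge R_1$,*

$$X(\lambda)-X(4R^2\lambda)\ge\frac{c_*}2\,\frac{(\log R)^2}{g(4R^2\lambda)}.$$

*Proof.* Take $R_1\ge\max\{R_*,C_g^4\}$, to be enlarged below. Rescale with $N=R\lambda$, and put

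$$\ell=\log R,\qquad \nu=\frac1{Xg(R^2\lambda)}.$$

Monotonicity of $g$ and (15) give $R^{-2}\le\nu\le R^{-1}$, as well as

$$\tilde m(\xi)\le\begin{cases}R^{-1}|\xi|^{\beta-1/4},&|\xi|<1/R,\\ R^{-1}|\xi|^\beta,&|\xi|\ge1/R,\end{cases}\qquad\tilde m(\xi)\ge\begin{cases}\nu|\xi|^\beta,&|\xi|\le R,\\ \nu|\xi|^{\beta-1/4},&|\xi|>R.\end{cases}$$

Thus $\tilde m$ is admissible in Proposition 4. Hypothesis 1 of that proposition holds at all times, by (18) and the definition of $X$. Define $A$ using $\tilde u$. Since $\beta-\frac14\ge\frac94$, Lemma 3 at frequency $1/R$ gives

$$\frac d{dt}\|\tilde u_{>1/R}\|^2\le-2\nu A^2+CR^{-\beta}. \tag{19}$$

We claim that at every time $t$,

$$\|\tilde u_{>R}(t)\|^2\le1-c_*\nu\ell^2. \tag{20}$$

For large $R$ we have $c_*\nu\ell^2\le R^{-1/2}$. It therefore suffices to consider times at which $\|\tilde u_{>R}(t)\|^2\ge1-R^{-1/2}$.

By (17) and (19), $\|\tilde u_{>1/R}(t)\|^2\le\frac1{16}+CR^{-\beta}t$. Hence any such time satisfies $t\ge1$, and Proposition 4 applies on $[t-1,t]$. Integrating (19) over this interval gives

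$$\|\tilde u_{>R}(t)\|^2\le\|\tilde u_{>1/R}(t)\|^2\le1-2c_*\nu\ell^2+CR^{-\beta}.$$

Since $\nu\ge R^{-2}$ and $\beta>2$, this proves (20) for large $R$.

It follows that $e(R^2\lambda)\le X(1-\frac12c_*\nu\ell^2)$. The right side is at least $X/2$. By (16), it also bounds $X(4R^2\lambda)$. The lemma follows because $X\nu\ge1/g(4R^2\lambda)$. ∎

**Lemma 6.** *There are $M\ge1$ and $\delta\in(0,\frac12)$ such that, for all large $\lambda$ with $\mathcal R(\lambda)\le R_1$,*

$$X(4M\lambda)\le(1-\delta)X(\lambda).$$

*Proof.* Let $C\ge1$ be the constant in the flux bound of Lemma 3, and define $M$ by $M^\beta=16CR_1$. Rescale with $N=\lambda$. Apply (14) with $\varepsilon$ so small that $M^\varepsilon\le2$. For large $\lambda$, it gives $\tilde m(\xi)\ge M^\beta/(4R_1)$ when $|\xi|>M$.

Let $a=\|\tilde u_{>1}\|^2$ and $b=\|\tilde u_{>M}\|^2$. Then $b\le a\le1$, and $b(0)\le\frac1{16}$ by (17). Lemma 3 applies at frequencies $M$ and $1$, and gives

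$$b'\le CM^\beta,\qquad a'\le C-\frac{M^\beta}{2R_1}b=C-8Cb.$$

Suppose $b(t)\ge\frac12$, and put $\tau=1/(4CM^\beta)$. The first inequality shows that $t>\tau$ and that $b\ge\frac14$ on $[t-\tau,t]$. The second then gives

$$b(t)\le a(t)\le1-C\tau=1-\frac1{4M^\beta}.$$

This bound on $b(t)$ also holds when $b(t)<\frac12$. Thus $e(M\lambda)\le(1-\delta)X(\lambda)$ with $\delta=1/(8M^\beta)$. Now apply (16). ∎

### 4.3. The Reynolds number cannot stay large

We claim that $\mathcal R(\lambda)\le R_1$ for arbitrarily large $\lambda$. Suppose not. Starting from a large $\lambda_0$, define

$$X_j=X(\lambda_j),\qquad g_j=g(\lambda_j),\qquad r_j=X_jg_j>R_1,\qquad\lambda_{j+1}=4r_j^2\lambda_j.$$

Then $\lambda_j\to\infty$. By (15) and $r_j\ge C_g^4\ge16$,

$$g_{j+1}\le r_jg_j=r_j^2/X_j,\qquad\text{and hence}\qquad r_{j+1}\le r_j^2.$$

Consequently,

$$\log\frac{\lambda_{j+2}}{\lambda_{j+1}}\lesssim\log r_j,\qquad\log(2+g_{j+1})\lesssim\log r_j\,\log(2+1/X_j).$$

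The function $z\mapsto\log(2+z)/z$ is decreasing on $(0,\infty)$. Using this and Lemma 5, we get

$$\begin{aligned}\int_{\lambda_{j+1}}^{\lambda_{j+2}}\frac{\log(2+g(s))}{s\,g(s)}\,ds&\lesssim\frac{(\log r_j)^2}{g_{j+1}}\log\Big(2+\frac1{X_j}\Big)\\&\lesssim(X_j-X_{j+1})\log\Big(2+\frac1{X_j}\Big)\\&\le\int_{X_{j+1}}^{X_j}\log\Big(2+\frac1x\Big)dx.\end{aligned}$$

The last integrals sum to at most $\int_0^{X_0}\log(2+1/x)\,dx<\infty$. This contradicts (3) and proves the claim.

### 4.4. Conclusion

Choose $\lambda_*$ with $\mathcal R(\lambda_*)\le R_1$. Take it so large that, for all $\lambda\ge\lambda_*$, the size requirement of Lemma 6 is met and $(1-\delta)g(4M\lambda)\le g(\lambda)$. Induction on $j$ gives

$$\mathcal R\big((4M)^j\lambda_*\big)\le R_1,\qquad X\big((4M)^j\lambda_*\big)\le(1-\delta)^jX(\lambda_*).$$

So $e(\lambda)$ decays at least like a negative power of $\lambda$. Therefore

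$$\sup_{t<T}\|u(t)\|_{H^\sigma}<\infty\qquad\text{for some }\sigma\in(0,1). \tag{21}$$

This bound is subcritical. Put $\varepsilon=\sigma/4$, fix an integer $k\ge\beta+1$, and let $n=k+(\beta-\varepsilon)/2$. From now on constants may depend on $g$ and on the bound (21). By (14), $m(\xi)\ge c(1+|\xi|)^{\beta-\varepsilon}-C$. The usual $H^k$ estimate and the bound $\|\nabla u\|_\infty\le C\|u\|_{H^{\beta+\varepsilon}}$ give

$$\frac d{dt}\|u\|_{H^k}^2+c\|u\|_{H^n}^2\le C\big(1+\|u\|_{H^{\beta+\varepsilon}}\big)\|u\|_{H^k}^2.$$

By interpolation between $H^\sigma$ and $H^n$, the right side is at most $C(1+\|u\|_{H^n}^q)$, where

$$q=\frac{\beta+\varepsilon+2k-3\sigma}{n-\sigma}=2-\frac{\sigma-2\varepsilon}{n-\sigma}<2.$$

Young's inequality yields $\frac d{dt}\|u\|_{H^k}^2\le C$. Hence $T=\infty$. ∎

## 5. Proof of Theorem 2

We follow fluid particles backward in self-similar time. We show that every particle with nonzero vorticity converges to a saddle point, and that such particles form a null set. In this section, constants may depend on the profile.

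Put

$$V=\gamma y+U,\quad\Omega=\operatorname{curl}U=\operatorname{curl}V,\quad\kappa=1-2\gamma>0,\quad\Pi=P-\tfrac12\gamma(1-\gamma)|y|^2.$$

Then (4) becomes

$$V\cdot\nabla V=-\kappa V-\nabla\Pi,\qquad\operatorname{div}V=3\gamma. \tag{22}$$

Let $Y_s$ be the flow of $-V$. Since $V\cdot y>0$ for large $|y|$, every orbit exists and is bounded for $s\ge0$. Each $Y_s$ is a $C^1$ diffeomorphism onto its image, with $\det DY_s=e^{-3\gamma s}$. Let $\Gamma(a)$ be the set of limit points of $Y_s(a)$ as $s\to\infty$. This set is nonempty, compact and connected.

**Step 1. Orbits slow down.** By (22), the function $H=\frac12|V|^2+\Pi$ satisfies

$$\frac d{ds}H(Y_s(a))=\kappa|V(Y_s(a))|^2.$$

Thus $s\mapsto V(Y_s(a))$ is square integrable on $[0,\infty)$. It is also Lipschitz, so it tends to zero. In particular, $V=0$ on $\Gamma(a)$.

**Step 2. The Cauchy formula.** Let $c$ be a closed $C^1$ curve, and set $I(s)=\oint_{Y_s\circ c}V\cdot dy$. By (22) and the variational equation $\partial_sDY_s=-DV(Y_s)DY_s$,

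$$I'(s)=\kappa I(s)+\oint_{Y_s\circ c}\nabla\big(\Pi-\tfrac12|V|^2\big)\cdot dy=\kappa I(s).$$

Apply Stokes' theorem to small discs centered at $a$ and to their images, and let the radii tend to zero. This gives

$$\det DY_s(a)\,DY_s(a)^{-1}\Omega(Y_s(a))=e^{\kappa s}\Omega(a).$$

Therefore $\zeta(s):=\Omega(Y_s(a))=e^{(1+\gamma)s}DY_s(a)\Omega(a)$, and

$$\zeta'=\big[(1+\gamma)\mathrm{Id}-DV(Y_s(a))\big]\zeta. \tag{23}$$

In Steps 3 and 4, fix $a$ with $\Omega(a)\ne0$ and write $\Gamma=\Gamma(a)$. Then $\zeta$ is bounded and never vanishes.

**Step 3. The set $\Gamma$ contains a saddle.** We claim that, for some $z\in\Gamma$, the matrix $DV(z)$ has an eigenvalue with real part at least $1+\gamma$.

Suppose not. Then $G(z)=(1+\gamma)\mathrm{Id}-DV(z)$ has its spectrum in the open right half-plane for every $z\in\Gamma$. By compactness, there is $\tau>0$ such that $|e^{\tau G(z)}\eta|\ge3|\eta|$ for all $z\in\Gamma$ and $\eta\in\mathbb R^3$.

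Let $z_s\in\Gamma$ be a nearest point to $Y_s(a)$. By Step 1,

$$\sup_{s\le s'\le s+\tau}|Y_{s'}(a)-z_s|\to0\qquad(s\to\infty).$$

On $[s,s+\tau]$, the matrix in (23) is therefore $G(z_s)+o(1)$. Hence $|\zeta(s+\tau)|\ge2|\zeta(s)|$ for all large $s$. This contradicts the boundedness of $\zeta$ and proves the claim.

Since $\gamma<1/2$, we have $\operatorname{tr}DV(z)=3\gamma<1+\gamma$. So $DV(z)$ also has an eigenvalue with negative real part.

**Step 4. The orbit converges to $z$.** If $DV(z)$ is invertible, then $z$ is an isolated zero of $V$, and connectedness gives $\Gamma=\{z\}$.

Otherwise, because the dimension is three, the eigenvalues of $DV(z)$ are $0$, $\mu_+>0$ and $\mu_-<0$. Choose affine coordinates $(y_0,y_+,y_-)$, centered at $z$, that diagonalize $DV(z)$. Let $(V_0,V_+,V_-)$ be the corresponding components of $V$.

The functions $(y_0,V_+,V_-)$ form a $C^1$ chart near $z$, and $dV_0(z)=0$. Let $Q$ be a small open box in this chart, centered at $z$, on which $|\partial V_0/\partial V_\pm|\le1$. All zeros of $V$ in $Q$ lie on the axis $V_+=V_-=0$.

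Suppose $\Gamma\ne\{z\}$. Since $\Gamma$ is connected and $\Gamma\cap Q$ lies on the axis, $\Gamma$ contains a nonempty open segment $J$ of the axis. Let $Q'\subset Q$ be the open box lying over $J$. Since $V_0=0$ on $J$, we have

$$|V_0|\le|V_+|+|V_-|\qquad\text{on }Q'.$$

The vector $\eta(s)=V(Y_s(a))$ solves $\eta'=-DV(Y_s(a))\eta$. While the orbit is in $Q'$, we therefore have, for almost every $s$,

$$\frac d{ds}\big(|\eta_-|-|\eta_+|\big)\ge|\mu_-||\eta_-|+\mu_+|\eta_+|-C\sup_Q|DV-DV(z)|\,|\eta|\ge c|\eta|,$$

provided $Q$ was chosen small enough. So the length of the orbit during any interval $[s_1,s_2]$ spent in $Q'$ is at most $C(|\eta(s_1)|+|\eta(s_2)|)$. By Step 1, this tends to zero as $s_1\to\infty$, uniformly in $s_2$.

Fix $z'\in J$. The orbit comes arbitrarily close to $z'$ at arbitrarily late times. By the length bound, it eventually remains in any given neighborhood of $z'$. Hence $\Gamma=\{z'\}$, contradicting $J\subset\Gamma$. We conclude that $Y_s(a)\to z$.

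**Step 5. Saddles attract only a null set.** Let $Z$ be the set of zeros of $V$ at which $DV$ has an eigenvalue with negative real part. For $z\in Z$, split $\mathbb R^3=E_u\oplus E_{cs}$ into the spectral subspaces of $-DV(z)$ with positive and nonpositive real parts. Then $E_u\ne\{0\}$.

Choose $b>0$ and an inner product making the splitting orthogonal, such that

$$\langle-DV(z)\eta,\eta\rangle\ge3b|\eta|^2\ \text{ on }E_u,\qquad\langle-DV(z)\eta,\eta\rangle\le b|\eta|^2\ \text{ on }E_{cs}.$$

Let $B_z$ be an open ball around $z$ on which $DV-DV(z)$ has operator norm at most $b$. Let $N_z$ be the set of points whose orbits stay in $B_z$ for all $s\ge0$.

If $h(s)$ is the difference of two such orbits, then $q=|h_u|^2-|h_{cs}|^2$ satisfies

$$q'\ge6b|h_u|^2-2b|h_{cs}|^2-2b|h|^2=4bq.$$

Since $q$ is bounded, $q(0)\le0$. Thus $N_z$ is a Lipschitz graph over a subset of the proper subspace $E_{cs}$, and it has measure zero.

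Countably many balls $B_{z_i}$ cover $Z$. By Steps 3 and 4, the orbit of any point with $\Omega\ne0$ converges to a point of $Z$. It therefore eventually stays in one of these balls. Hence

$$\{\Omega\ne0\}\subset\bigcup_i\bigcup_{n\in\mathbb N}Y_n^{-1}(N_{z_i}).$$

The right side is null and the left side is open, so $\Omega\equiv0$. Then $U$ is harmonic, and sublinear growth forces it to be constant. ∎

## References

[BMR] D. Barbato, F. Morandin, M. Romito, *Global regularity for a slightly supercritical hyperdissipative Navier–Stokes system*, Anal. PDE 7 (2014); arXiv:1407.6734.

[C] D. Chae, *Nonexistence of self-similar singularities for the 3D incompressible Euler equations*, Comm. Math. Phys. 273 (2007).

[ChS] D. Chae, R. Shvydkoy, *On formation of a locally self-similar collapse in the incompressible Euler equations*, Arch. Ration. Mech. Anal. 209 (2013).

[CW] D. Chae, J. Wolf, *Energy concentrations and Type I blow-up for the 3D Euler equations*, Comm. Math. Phys. 376 (2020); arXiv:1706.02020.

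[CS] A. Cheskidov, R. Shvydkoy, *A unified approach to regularity problems for the 3D Navier–Stokes and Euler equations: the use of Kolmogorov's dissipation range*, J. Math. Fluid Mech. 16 (2014).

[CH] M. Colombo, S. Haffter, *Global regularity for the hyperdissipative Navier–Stokes equation below the critical order*, J. Differential Equations 275 (2021).

[CET] P. Constantin, W. E, E. S. Titi, *Onsager's conjecture on the energy conservation for solutions of Euler's equation*, Comm. Math. Phys. 165 (1994).

[CIV1] P. Constantin, M. Ignatova, V. Vicol, *On putative self-similarity for incompressible 3D Euler*, arXiv:2602.17570.

[CIV2] P. Constantin, M. Ignatova, V. Vicol, *Regularity for axisymmetric Navier–Stokes with an Euler length*, arXiv:2609.20762.

[CD] G. Crippa, C. De Lellis, *Estimates and regularity results for the DiPerna–Lions flow*, J. Reine Angew. Math. 616 (2008).

[HR] J. K. Hale, G. Raugel, *Convergence in gradient-like systems with applications to PDE*, Z. Angew. Math. Phys. 43 (1992).

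[LR] Z. Lei, X. Ren, *A simplified proof of finite-time blowup of Navier–Stokes with smooth forcing*, arXiv:2611.41379.

[L] J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, 1969.

[O] OpenAI, *Finite time blowup for Navier–Stokes*, manuscript, September 2026.

[T1] T. Tao, *Global regularity for a logarithmically supercritical hyperdissipative Navier–Stokes equation*, Anal. PDE 2 (2009); arXiv:0906.3070.

[T2] T. Tao, *Finite time blowup for an averaged three-dimensional Navier–Stokes equation*, J. Amer. Math. Soc. 29 (2016); arXiv:1402.0290.
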